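# The Borodin–Kostochka conjecture holds for maximum degree at least 25

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Kostochka conjectured in 1977 that every graph with maximum degree $\Delta\ge 9$ satisfies $\chi\le\max\{\omega,\Delta-1\}$. This was previously known for $\Delta\ge750$. We prove it for $\Delta\ge25$, without probability or computation. A list version of the recolouring walk of Mozhan and Rabern gives a vertex order in which greedy colouring has spare choices outside a family of disjoint cliques. We use these choices to keep one $3\times3$ determinant nonzero for each clique, which lets us finish the colouring.

## 1. Introduction

Graphs are finite and simple. We write $\chi,\omega,\Delta$ for the chromatic number, clique number and maximum degree. Brooks' theorem gives $\chi\le\max\{\omega,\Delta\}$ when $\Delta\ge3$.

**Conjecture (Borodin and Kostochka [4]).** Every graph with $\Delta\ge9$ satisfies $\chi\le\max\{\omega,\Delta-1\}$.

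For general graphs, the conjecture was known in the following ranges.

| Range | Authors |
|---|---|
| $\Delta\ge10^{14}$ | Reed [12], 1999 |
| $\Delta\ge5.3\cdot10^6$ | Liu, Sun, Wang and Zeng [9], March 2026 |
| $\Delta\ge750$ | Chen [5], November 2026 |

These proofs are probabilistic, and the last is computer-assisted. Recolouring arguments have given weaker conclusions at small degrees. Rabern [11] showed that a critical graph with $\chi=\Delta\ge6$ has a clique of more than $\lfloor\Delta/2\rfloor-2$ vertices of degree $\Delta$. Cranston and Rabern [7] showed that $\chi=\Delta\ge13$ implies $\omega\ge\Delta-3$.

Our main result is the following.

**Theorem 1.** Every graph with $\Delta\ge25$ satisfies $\chi\le\max\{\omega,\Delta-1\}$.

We do not settle the remaining cases $9\le\Delta\le24$.

The first half of the proof is a theorem about lists that omit at most two colours of a common palette.

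**Theorem 2.** Let $k\ge24$. Let $H$ be a graph with lists $L(v)\subseteq[k]=\{1,\dots,k\}$ such that $|L(v)|\ge\max\{k-2,\,d_H(v)-1\}$ for all $v$. If $H$ is not $L$-colourable, then $\omega(H)\ge\lfloor3k/4\rfloor-1\ge17$.

Its proof uses the key idea of Rabern [11], which builds on Mozhan [10]. One splits the colours into groups, minimises the number of edges inside the groups, and moves one exceptional vertex between groups until the walk runs into itself. We also borrow the word "club", and the device of moving each vertex at most once, from [7].

Theorem 2 implies that a minimal counterexample to Theorem 1 can be built from disjoint cliques by repeatedly adding a vertex with at least three neighbours already present. Colouring the added vertices in reverse order leaves at least two choices at each step. The second half of the proof shows that these choices suffice to make all the cliques colourable. It encodes Hall's condition by a polynomial, in the spirit of Alon and Tarsi [2].

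We identify vertex sets with the subgraphs they induce, and write $X+v$ and $X-v$ for adding and removing an element. A vertex or set is *complete* to a set if all possible edges between them are present.

## 2. Quoted results

Besides the theorems of Brooks and Hall, we use three published results.

**Theorem A (Borodin [3]; Erdős, Rubin and Taylor [8]).** If a connected graph is not colourable from lists with $|L(v)|\ge d(v)$, then each of its blocks is complete or an odd cycle.

**Theorem B (Cranston and Rabern [6, §2.1]).** Let $\Delta\ge9$. Among graphs with maximum degree $\Delta$ and $\omega<\Delta\le\chi$, let $G$ have the fewest vertices and, subject to this, the most edges. Then no $4$-clique of $G$ has $\Delta-4$ common neighbours.

In the terminology of [6], $G$ is a $\Delta$-mule, and Theorem B is the exclusion of $K_4\vee E_{\Delta-4}$ as a subgraph.

The *fractional width* $w^*(\mathcal F)$ of a hypergraph $\mathcal F$, with multiple edges allowed, is the minimum of $\sum_F f(F)$ over all $f:\mathcal F\to\mathbb R_{\ge0}$ such that $\sum_F f(F)|E\cap F|\ge1$ for every $E\in\mathcal F$.

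**Theorem C (Aharoni, Berger and Meshulam [1, Theorem 1.5]).** If $w^*(\bigcup_{i\in I}\mathcal F_i)>|I|-1$ for every nonempty $I\subseteq[n]$, then there are pairwise disjoint edges $F_i\in\mathcal F_i$, $i\in[n]$.

**Corollary D.** Suppose the edges of a loopless multigraph of maximum degree at most $6$ are partitioned into classes of size $12$. Then some matching contains an edge of every class.

*Proof.* Let $\mathcal F$ be a union of $t$ classes. Summing the constraints on $f$ over all $E\in\mathcal F$ gives $12t\le\sum_Ff(F)\sum_E|E\cap F|\le12\sum_Ff(F)$. Hence $w^*(\mathcal F)\ge t$, and Theorem C applies. ∎

## 3. The recolouring walk with lists

In this section we prove Theorem 2. We may assume that every proper induced subgraph of $H$ is $L$-colourable.

Partition $[k]$ into sets $C_1,\dots,C_4$ with $6\le|C_j|\le\lceil k/4\rceil$. Put $L_j(v)=L(v)\cap C_j$ and $\ell_j(v)=|L_j(v)|$. Then $\ell_j(v)\ge|C_j|-2\ge4$.

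A *state* consists of a vertex $x$, called the *hole*, and a partition $(V_1,\dots,V_4)$ of $H-x$ in which each $V_j$ is $L_j$-colourable. States exist by the minimality of $H$. Write $d_j(v)=|N(v)\cap V_j|$.

No set $V_j+x$ is $L_j$-colourable. Therefore
$$d_j(x)\ge\ell_j(x)\quad\text{for all }j,\qquad \sum_j\bigl(d_j(x)-\ell_j(x)\bigr)\le1. \tag{1}$$
Call $j$ *tight* if $d_j(x)=\ell_j(x)$. At least three indices are tight.

A *port* is a clique $P\subseteq V_j$ with $|P|\ge|C_j|-2$ such that $d_j(v)=\ell_j(v)-1$ for all $v\in P$. Every port has at least four vertices.

**Lemma 3.** Consider any state with hole $x$.

(a) The vertex $x$ has at most one neighbour in the union of the ports to which it is not complete.

(b) If $x$ is complete to a port $P\subseteq V_j$ and $p\in P$, then replacing $V_j$ by $V_j+x-p$ gives a state with hole $p$. If $j$ was tight, then $P+x-p$ is a port of the new state.

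*Proof.* (a) Let $F_j$ be the union of the ports in $V_j$ to which $x$ is not complete. Any $L_j$-colouring of $(V_j\setminus F_j)+x$ would extend greedily to $F_j$, as follows. First colour the neighbours of $x$ in $F_j$. Each such vertex $v$ has degree $\ell_j(v)$ in $V_j+x$ and has an uncoloured neighbour in $F_j\setminus N(x)$. Then colour $F_j\setminus N(x)$, where each vertex $v$ has degree $\ell_j(v)-1$.

So $(V_j\setminus F_j)+x$ is not $L_j$-colourable, and $x$ has at least $\ell_j(x)$ neighbours in $V_j\setminus F_j$. Now apply (1).

(b) Colour $V_j\setminus P$. By (1), $x$ has fewer than $\ell_j(x)$ neighbours there, so we can colour $x$. Each $v\in P-p$ has degree $\ell_j(v)-1$ in $V_j+x-p$, so we can finish greedily. If $j$ was tight, then $x$ has degree $\ell_j(x)-1$ in the new part. ∎

We call the operation in (b) an *exchange*. It does not affect ports in the other parts.

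**Lemma 4.** Suppose $j$ is tight and the hole $x$ is complete to a port $A\subseteq V_j$. Put $Q=A+x$.

(a) Each vertex of $Q$ has at most one neighbour in the union of the ports outside $V_j$ to which it is not complete.

(b) Let $P$ be a port outside $V_j$. If some vertex of $Q$ is complete to $P$, then every vertex of $P$ with at least three neighbours in $Q$ is complete to $Q$. In particular, if three vertices of $Q$ are complete to $P$, then $Q$ is complete to $P$.

(c) If $Q$ is complete to ports $P\subseteq V_i$ and $P'\subseteq V_{i'}$, where $i,i',j$ are distinct, then $P$ is complete to $P'$.

*Proof.* By Lemma 3(b), any $v\in Q$ can be made the hole, with $Q-v$ a port and the other parts unchanged. So (a) follows from Lemma 3(a).

(b) Let $v\in Q$ be complete to $P$, and let $p\in P$ have at least three neighbours in $Q$. Make $v$ the hole and then exchange it with $p$. The hole $p$ has at least two neighbours in the port $Q-v$. By Lemma 3(a) it is complete to $Q-v$, and hence to $Q$.

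(c) Suppose $p\in P$ and $p'\in P'$ are nonadjacent, and fix $a\in A$. Exchanging $x$ with $p$ shows that $V_i+x-p$ is $L_i$-colourable. Applying (1) to that state gives $d_j(p)\le\ell_j(p)+1$. Similarly $d_j(p')\le\ell_j(p')+1$. Making $a$ the hole and exchanging it with $p'$ shows that $V_{i'}+a-p'$ is $L_{i'}$-colourable.

Put $F=A-a+p+p'$. Every $v\in F$ has degree at most $\ell_j(v)$ in $V_j-a+p+p'$. Moreover, $F$ is a complete graph on at least five vertices with one edge removed. By Theorem A, an $L_j$-colouring of $V_j\setminus A$ extends to $F$. The three modified parts and the fourth part now give an $L$-colouring of $H$, a contradiction. ∎

A *club* is a component $R$ of some $V_j$ that contains a port $P$ such that

- $d_j(v)=\ell_j(v)$ for all $v\in R\setminus P$, and
- at most one vertex of $P$ has a neighbour in $R\setminus P$.

The club determines its port. A vertex of $P$ is *free* if it has no neighbour in $R\setminus P$.

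Call a state *optimal* if it minimises
$$\Phi=\sum_j\Bigl(|E(H[V_j])|-\sum_{v\in V_j}\ell_j(v)\Bigr)$$
and, subject to this, minimises the total number of components of the four parts that are not clubs.

**Lemma 5.** In an optimal state with hole $x$, if $j$ is tight, then $N(x)\cap V_j$ is the port of a club.

*Proof.* Let $T$ be the component of $x$ in $V_j+x$. It is not $L_j$-colourable. We claim that for every $y\in T$, the graph $T-y$ is $L_j$-colourable and $d_T(y)=\ell_j(y)$.

This holds for $y=x$. Suppose it holds for $y$, and let $y'$ be a neighbour of $y$ in $T$. In a colouring of $T-y$, the neighbours of $y$ carry the colours of $L_j(y)$, each exactly once. Giving $y$ the colour of $y'$ and uncolouring $y'$ yields a colouring of $T-y'$. Hence $d_T(y')\ge\ell_j(y')$. Replacing $V_j$ by $V_j+x-y'$ gives a state and changes $\Phi$ by $\ell_j(y')-d_T(y')$, so equality holds. The claim follows because $T$ is connected.

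Choose a vertex $y$ of an endblock of $T$ that is not a cut vertex of $T$. (If $T$ is 2-connected, it is its own endblock.) Since $d_T(y)\ge4$, Theorem A shows that this block is complete. Replacing $V_j$ by $V_j+x-y$ preserves $\Phi$. It replaces the components of $T-x$ by the single club $T-y$, whose port is $N_T(y)$. By optimality, every component of $T-x$ was already a club.

The port of each such component consists exactly of its neighbours of $x$. Since $d_j(x)\le|C_j|<2(|C_j|-2)$, there is only one component. ∎

We say that $x$ is *attached* to the clubs given by Lemma 5. Two clubs in different parts are *joined* if their ports are complete to each other.

Suppose $x$ is attached to a club $R$ with port $P$, and exchange $x$ with a free vertex $y\in P$. Then $R+x-y$ is a club with port $P+x-y$, and all other components are unchanged. The new state is optimal, and $y$ is attached to $R+x-y$. We regard $R+x-y$ as the same club as $R$, and say that $x$ *enters* and $y$ *leaves*. By Lemma 4(b) with $Q=P+x$, this move does not change which pairs of clubs are joined.

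*Proof of Theorem 2.* Suppose that $\omega(H)<\lfloor3k/4\rfloor-1$.

If the hole $x$ of an optimal state is attached to $R$, then it is also attached to a club in another part that is not joined to $R$. Otherwise, by Lemma 4(c), $x$ and the ports of its attached clubs would form a clique of size
$$1+\sum_{j\text{ tight}}\ell_j(x)\ge1+\bigl(k-\lceil k/4\rceil\bigr)-2=\lfloor3k/4\rfloor-1.$$

Start with an optimal state whose hole $x_0$ is attached to a club $R_1$. At step $n$, let $x_{n-1}$ enter $R_n$, and let a free vertex $x_n\notin\{x_0,\dots,x_{n-1}\}$ leave. Then choose a club $R_{n+1}$ in another part such that $x_n$ is attached to $R_{n+1}$ and $R_{n+1}$ is not joined to $R_n$.

A vertex that enters a port stays there. Step $n$ is possible whenever $R_n$ is being entered for the first or second time. Indeed, its port has at least four vertices, of which at most one is not free and at most one is an earlier hole.

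There are finitely many clubs, so we reach a first $n$ with $R_n=R_a=R_b$ for some $a<b<n$. Stop just before step $n$. Let $Q$ consist of $x_{n-1}$ and the current port of $R_n$, so $|Q|\ge5$.

The vertices $x_a$ and $x_b$ lie in the current ports $P$ of $R_{a+1}$ and $P'$ of $R_{b+1}$, respectively; possibly $P=P'$. These clubs lie outside the part containing $R_n$ and are not joined to $R_n$. Let $X$ and $X'$ be the sets of vertices of $Q$ complete to $P$ and to $P'$, respectively. By Lemma 4(b), $|X|,|X'|\le2$. By Lemma 4(a),
$$Q\cap N(x_a)\cap N(x_b)\subseteq X\cup X'. \tag{2}$$

The set $Q\setminus\{x_{b-1},x_{n-1}\}$ has at least three vertices. They belonged to the port just after step $a$ and just after step $b$, so they are adjacent to both $x_a$ and $x_b$. By (2), both $X$ and $X'$ are nonempty. Lemma 4(b) now shows that $x_a$ and $x_b$ are complete to $Q$. Then (2) gives $|Q|\le4$, a contradiction. ∎

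## 4. The structure of a counterexample

Suppose Theorem 1 fails for some $\Delta\ge25$, and put $k=\Delta-1$. By Brooks' theorem, a counterexample has $\omega<\Delta=\chi$. Choose $G$ as in Theorem B. By minimality and Brooks' theorem, every proper induced subgraph of $G$ is $k$-colourable. In particular, all degrees in $G$ are $\Delta-1$ or $\Delta$.

### 4.1 A generating family of cliques

For $X\subseteq V(G)$, let $\operatorname{cl}(X)$ be obtained from $X$ by repeatedly adding a vertex with at least three neighbours in the current set, for as long as possible.

**Lemma 6.** There is a family $\mathcal K$ of disjoint cliques, with union $B$, such that $\operatorname{cl}(B)=V(G)$ and, for every $K\in\mathcal K$:

- $15\le|K|\le17$;
- each vertex of $K$ has at most $|K|-15$ neighbours in $B\setminus K$.

*Proof.* Suppose $H=G-\operatorname{cl}(X)$ is nonempty. Colour $\operatorname{cl}(X)$ with $k$ colours, and give each vertex of $H$ the list of colours not used on its neighbours. Each vertex of $H$ has at most two neighbours in $\operatorname{cl}(X)$, so these lists satisfy the hypotheses of Theorem 2. Hence $H$ contains a $17$-clique.

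It follows that the union of a maximal family of disjoint $17$-cliques has closure $V(G)$. Take a minimal subfamily with this property. For a member $Q$, let $W_Q$ be the closure of the union of the other members. Then $|Q\cap W_Q|\le2$, since otherwise $Q\subseteq W_Q$ and $Q$ could be omitted.

Replace each $Q$ by $K=Q\setminus W_Q$. Since $Q\subseteq\operatorname{cl}(K)$, the union $B$ of the new cliques has closure $V(G)$. A vertex of $K$ has at most two neighbours in $W_Q$. These include the $17-|K|$ vertices of $Q\cap W_Q$ and, in addition, all its neighbours in $B\setminus K$. ∎

Attach a new pendant vertex to each vertex of degree $\Delta-1$, and call the resulting graph $G^+$. From now on neighbourhoods are taken in $G^+$, so every vertex of $G$ has exactly $\Delta$ neighbours. We will find a $k$-colouring of $G^+$, which is a contradiction.

In a partial colouring, a colour is *available* at a vertex if none of its neighbours has that colour. We use the following fact repeatedly:
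$$\text{a vertex with $m$ uncoloured neighbours has at least $m-1$ available colours.} \tag{3}$$

For $z\in K\in\mathcal K$, put $T_z=N(z)\setminus K$.

### 4.2 A determinant

For a set $A$ of variables, let $\sigma(A)$ and $\tau(A)$ be its first and second elementary symmetric polynomials. Define
$$D(A_1,A_2,A_3)=\det\begin{pmatrix}1&\sigma(A_1)&\tau(A_1)\\1&\sigma(A_2)&\tau(A_2)\\1&\sigma(A_3)&\tau(A_3)\end{pmatrix}.$$
The degree of $D$ in any one variable is at most $2$. It is also at most the number of sets $A_i$ containing that variable.

In the row of a set $A$, the coefficient of $p\in A$ is $(0,1,\sigma(A-p))$. For distinct $p,q\in A$, the coefficient of $pq$ is $(0,0,1)$. This gives three identities, in which coefficients are polynomials in the other variables.

- **(D1)** If $p$ lies only in $A_1$ and $q$ only in $A_2$, the coefficient of $pq$ in $D$ is $\pm(\sigma(A_1-p)-\sigma(A_2-q))$.
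- **(D2)** If distinct $p,q$ both lie only in $A_1$, the coefficient of $pq$ in $D$ is $\pm(\sigma(A_2)-\sigma(A_3))$.
- **(D3)** If $p\in(A_1\cap A_2)\setminus A_3$, the coefficient of $p^2$ in $D$ is $\pm(\sigma(A_1)-\sigma(A_2))$.

We regard the colours $1,\dots,k$ as real numbers, and vertices as variables whose values are their colours.

**Lemma 7.** Let $Z=\{u,v,w\}$ be a triangle in $K\in\mathcal K$. Let $c$ be a proper partial $k$-colouring that leaves $Z$ uncoloured and colours all its neighbours outside $Z$. If $D(T_u,T_v,T_w)$ is nonzero at $c$, then $c$ extends to $Z$.

*Proof.* For $z\in Z$, let $M_z$ be the multiset of colours on its $k-1$ neighbours outside $Z$. Each $z$ has an available colour. If $c$ does not extend, Hall's theorem leaves two possibilities.

First, two vertices $z,z'$ may have the same unique available colour. Then $M_z=M_{z'}$. Removing the colours on $K\setminus Z$ shows that $T_z$ and $T_{z'}$ carry the same multiset of colours. So two rows of the determinant are equal.

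Second, at most two colours may be available on $Z$ altogether. Then some set $C$ of $k-2$ colours is contained in every $M_z$, and $M_z$ has one further element $\gamma_z$. Thus, as polynomials in $t$,
$$\prod_{y\in K\setminus Z}(1+c(y)t)\prod_{x\in T_z}(1+c(x)t)=(1+\gamma_zt)\prod_{\gamma\in C}(1+\gamma t).$$
The three right-hand sides lie in a two-dimensional space. Hence the three polynomials $\prod_{x\in T_z}(1+c(x)t)$ are linearly dependent. Their coefficients of $1,t,t^2$ are the rows of the determinant.

In both cases the determinant vanishes. ∎

### 4.3 Light neighbours

A vertex $x\notin K$ is *heavy* for $K$ if it has at least four neighbours in $K$. It is *light* for $K$ if it has one, two or three.

**Lemma 8.** For every $z\in K\in\mathcal K$, at least two vertices of $T_z$ are light for $K$.

*Proof.* Suppose that two heavy vertices $x,x'\in T_z$ have different neighbourhoods in $K$, and that neither is complete to $K$. By symmetry, there is $v\in K$ adjacent to $x$ but not to $x'$. Choose $w\in K\setminus N(x)$, and colour $G^+-(K\cup\{x,x'\})$.

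By (D3), the coefficient of $x^2$ in $D(T_z,T_v,T_w)$ is $\pm(\sigma(T_z)-\sigma(T_v))$, which has degree one in $x'$. By (3), we can colour $x'$ so that this coefficient is nonzero. Then $x$ has at least three available colours, and one of them makes $D$ nonzero. Colour $K\setminus\{z,v,w\}$ greedily using (3), and apply Lemma 7. This colours $G^+$, a contradiction.

So all heavy vertices of $T_z$ that are not complete to $K$ have the same neighbourhood in $K$. Hence some four vertices of $K$ are adjacent to every heavy vertex of $T_z$. If $T_z$ had at most one light vertex, these four would have at least $(|K|-4)+(|T_z|-1)=\Delta-4$ common neighbours in $G$. This contradicts Theorem B. ∎

## 5. Choosing a triangle in each clique

Put $S=V(G^+)\setminus B$. Fix a linear order $\prec$ on $V(G^+)$ as follows. The new pendant vertices come first. Next comes $V(G)\setminus B$, in the reverse of an order in which it is added to form $\operatorname{cl}(B)$. Last comes $B$, in any order. Every vertex of $V(G)\setminus B$ has at least three later neighbours.

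For $z\in K\in\mathcal K$, let $s_z\prec f_z$ be the last two vertices of $T_z$ that are light for $K$. They exist by Lemma 8. Put $\beta_z=T_z\cap B$. By Lemma 6, $|\beta_z|\le2$, and every vertex of $B\setminus K$ has at most two neighbours in $K$. Since $B$ comes last,
$$\beta_z\subseteq\{s_z,f_z\}. \tag{4}$$

### Bundles

For $x\in S$, let $m(x)=|N(x)\cap B|$, and let $h(x)$ be the number of cliques of $\mathcal K$ for which $x$ is heavy. We partition the cliques for which $x$ is light into *bundles at $x$*. We require that $x$ has at most three neighbours in the union of each bundle, and that the number $b(x)$ of bundles satisfies
$$2h(x)+b(x)\le\max\{1,m(x)-2\}. \tag{5}$$

If $m(x)\le3$, use at most one bundle. If $m(x)\ge4$, start with singleton bundles. A clique containing one, two, or at least three neighbours of $x$ then contributes $0$, $1$, or at least $2$, respectively, to $m(x)-2h(x)-b(x)$. So (5) can fail only if every clique adjacent to $x$ contains exactly one neighbour of $x$, apart from at most one that contains two. In that case, merge cliques containing exactly three neighbours in total into one bundle. Then (5) holds.

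### Pools

Call distinct $z,z'\in K$ *mates* if $\beta_z=\beta_{z'}\ne\emptyset$. Each vertex has at most one mate, since vertices of $B\setminus K$ have at most two neighbours in $K$. In each $K$ we choose disjoint subsets, called *pools*, so that no two mates lie in different pools.

*Type I: some $z\in K$ has $\beta_z=\emptyset$.* Choose $w_K\in K$ with $f_{w_K}$ as early as possible. Then $f_{w_K}\in S$, so $\beta_{w_K}=\emptyset$. At most three vertices $z\in K$ have $f_z=f_{w_K}$, so at least twelve have $f_z\succ f_{w_K}$. From these choose pools $K^1,K^2$, each of size $6$.

*Type II: every $z\in K$ has $\beta_z\ne\emptyset$.* Then $|K|\ge16$ by Lemma 6. Choose pools $K^1,K^2,K^3$ of sizes $6,6,4$.

To meet the condition on mates, list the eligible vertices with the pairs of mates first, each pair consecutive. Then take successive blocks of the required even sizes.

### The selection

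Form an auxiliary multigraph whose vertices we call *resources*. There is one resource for each edge of $G$ between different cliques of $\mathcal K$. There is also one for each pair $(x,\mathcal B)$, where $x\in S$ and $\mathcal B$ is a bundle at $x$.

- A vertex $z\in K^1\cup K^2$ *needs* one resource for each $y\in\{s_z,f_z\}$. If $y\in B$, this is the edge $zy$. If $y\in S$, it is $(y,\mathcal B)$, where $\mathcal B$ is the bundle at $y$ containing $K$. Join these two resources by two parallel edges labelled $z$.
- A vertex $z\in K^3$ *needs* the edges $zy$ with $y\in\beta_z$. If there is only one, create a second resource needed by $z$ alone. Join the two resources by three parallel edges labelled $z$.

Each pool gives a class of $12$ edges. A bundle resource has degree at most $3\cdot2=6$, and every other resource has degree at most $2\cdot3=6$. By Corollary D, we can select one vertex from each pool so that no resource is needed by two selected vertices.

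Let $u_K\in K^1$ and $v_K\in K^2$ be the selected vertices. For Type II, let $w_K\in K^3$ be the third selected vertex. Put $Z_K=\{u_K,v_K,w_K\}$. These triangles have the following properties.

- **(P1)** There are no edges between different triangles $Z_K$. Indeed, by (4), each selected vertex needs all its edges to other cliques, and in Type I the vertex $w_K$ has no such edges.
- **(P2)** For each $x\in S$ and each bundle $\mathcal B$ at $x$, at most one vertex $z\in\bigcup_{K\in\mathcal B}\{u_K,v_K\}$ has $x\in\{s_z,f_z\}$.
- **(P3)** No two vertices of $Z_K$ are mates.
- **(P4)** Every vertex of $T_{w_K}\cap S$ that is light for $K$ precedes both $f_{u_K}$ and $f_{v_K}$. In Type I this follows from the choice of pools. In Type II it holds because $f_{u_K},f_{v_K}\in B$.

## 6. The colouring

We colour the vertices outside the triangles in the order $\prec$. Each clique will forbid a few colours at certain vertices, so that its determinant ends up nonzero.

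Fix $K$, and write $Z=Z_K=\{u,v,w\}$, dropping the subscripts. By (P1), every vertex of $T_u\cup T_v\cup T_w$ is coloured in this process. Call a pair $(z,x)$ with $z\in Z$ and $x\in T_z$ *controlled* if at least one of the following holds:

- $x$ is heavy for $K$;
- $x\in B$;
- $z\in\{u,v\}$ and $x\in\{s_z,f_z\}$.

By (P2), a vertex of $S$ that is light for $K$ belongs to at most one controlled pair.

Form a set of variables $A_z$ from $T_z$ as follows. If $(z,x)$ is controlled, keep the variable $x$. Otherwise replace it by a new variable $x^{(z)}$, called a *copy* of $x$. A copy has the same position in $\prec$ as its vertex, and receives the same value when that vertex is coloured. So the final value of
$$D_K=D(A_u,A_v,A_w)$$
is the determinant in Lemma 7. The definitions and (P4) give:

**(∗)** All copies are copies of vertices in $S$. The copies in $A_u$ strictly precede $s_u$, those in $A_v$ strictly precede $s_v$, and those in $A_w$ strictly precede both $f_u$ and $f_v$.

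**Lemma 9.** There are vertices $p\preceq q$, possibly equal, such that:

1. every copy strictly precedes $p$;
2. the coefficient $\Lambda$ of the monomial $pq$ in $D_K$ is a nonzero linear form;
3. every copy occurring in $\Lambda$ strictly precedes some non-copy variable occurring in $\Lambda$.

*Proof.* Suppose first that some $x\in B\setminus K$ is adjacent to two vertices $z,z'\in Z$. By Lemma 6, it is not adjacent to the third. Take $p=q=x$. By (D3), $\Lambda=\pm(\sigma(A_z)-\sigma(A_{z'}))$. By (P3), $\beta_z\ne\beta_{z'}$, so a vertex of $B$ occurs in $\Lambda$. All copies precede $B$, so the three conclusions hold.

Now suppose there is no such $x$. Together with (P2), this shows that $s_u,f_u,s_v,f_v$ are distinct, and that each of these variables lies in only one of $A_u,A_v,A_w$. By symmetry, assume $f_v\prec f_u$.

If $s_u\prec f_v$, take $p=f_v$ and $q=f_u$. By (D1),
$$\Lambda=\pm\bigl(\sigma(A_u-f_u)-\sigma(A_v-f_v)\bigr).$$
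Both $s_u$ and $s_v$ occur in $\Lambda$, and the conclusions follow from (∗).

If $f_v\prec s_u$, take $p=s_u$ and $q=f_u$. By (D2),
$$\Lambda=\pm\bigl(\sigma(A_v)-\sigma(A_w)\bigr).$$
Now $f_v$ occurs in $\Lambda$, and the conclusions again follow from (∗). ∎

**Lemma 10.** We can ensure that the final value of $D_K$ is nonzero by forbidding at each vertex $x$, when its turn comes, a set of colours determined by the earlier choices. The size of this set is at most $2$, and at most the number of controlled pairs containing $x$.

*Proof.* Take $p,q,\Lambda$ from Lemma 9. Substitute colours for variables as they are chosen.

Until $p$ is reached, we keep $\Lambda$ from becoming the zero polynomial. Let $y$ be the last variable occurring in $\Lambda$. By Lemma 9, $y$ is not a copy, and no copy of $y$ occurs in $\Lambda$. So $\Lambda$ can become zero only when $y$ is coloured, and only for one value. If $y\prec p$, we forbid that value at $y$. Note that $y$ belongs to a controlled pair.

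When $p$ is reached, $D_K$ is a nonzero polynomial, since its coefficient of $pq$ is nonzero. All copies have already received their values. From then on, at each vertex $x$ we forbid the values that would make $D_K$ the zero polynomial. The number of such values is at most the degree of $D_K$ in $x$, which satisfies both stated bounds. ∎

*Proof of Theorem 1.* Apply Lemma 10 to all cliques of $\mathcal K$ simultaneously. We check that each vertex $x$ outside the triangles has an available colour that no clique forbids.

Let $x\in S$. Each clique for which $x$ is heavy forbids at most two colours. By (P2), the cliques in any one bundle at $x$ forbid at most one colour in total. By (5), at most $\max\{1,m(x)-2\}$ colours are forbidden. If $x$ is a new pendant vertex, all $k$ colours are available. Otherwise $x$ has at least $\max\{3,m(x)\}$ uncoloured neighbours, so (3) gives at least $\max\{2,m(x)-1\}$ available colours. In either case $x$ can be coloured.

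Let $x\in K\setminus Z_K$, and suppose $x$ has $r$ neighbours in the triangles of other cliques. At most $r$ colours are forbidden at $x$. Those $r$ neighbours and the three vertices of $Z_K$ are uncoloured, so (3) gives at least $r+2$ available colours. Thus $x$ can be coloured.

We obtain a proper $k$-colouring of everything outside the triangles, with every $D_K$ nonzero. By Lemma 7 it extends to each $Z_K$, and by (P1) these extensions are compatible. Hence $G^+$, and so $G$, is $(\Delta-1)$-colourable. This contradiction proves Theorem 1. ∎
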